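\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\bw}{\bar{w}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\cp}{\operatorname{cp}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\eps}{\varepsilon}

\newtheorem{definition}{Definition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}

\title{Sharper Amortized Cell-Probe Lower Bounds for Dynamic Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bhattacharya, Henzinger and Neumann~\cite{BHN} gave a framework for amortized lower bounds of order $(\lg n/\lg\lg n)^2$. We give a framework that yields a trade-off between the amortized update time $t_u$ and the amortized query time $t_q$, for any cell size and with bounded error. Over fields of size $n^{\Theta(1)}$ and with cells of $\Theta(\lg n)$ bits, it recovers their two bounds and strengthens them as follows.
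\begin{enumerate}
\item For dynamic polynomial evaluation, $t_u=O(\lg n)$ forces $t_q=\Omega(\lg^2 n/\lg\lg\lg n)$. Over prime fields and binary fields, the whole trade-off holds even if a query returns only the {\em least significant bit} of the value.
\item For dynamic online matrix vector multiplication, $t_u=O(\lg n)$ forces $t_q=\Omega(n\lg^2 n/\lg\lg n)$.
\end{enumerate}
In the bit-probe model, the one-bit problem requires $\max(t_u,t_q)=\Omega((\lg n/\lg\lg\lg n)^2)$. We also show that, for cells of $\Theta(\lg n)$ bits, our trade-off is the best one that follows from the hypothesis of the framework. This includes the triple logarithm.
\end{abstract}

\section{Introduction}

A data structure for a \emph{dynamic problem} receives a sequence of \emph{updates} and \emph{queries}, and it must answer each query on arrival. We study how slow the queries must be, given the time spent on updates.

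\smallskip
\noindent {\bf The Cell-Probe Model.}
In this model~\cite{Yao}, the memory consists of cells of $w$ bits. An operation pays one unit for every cell it \emph{probes}, that is, reads or writes. Only the memory persists between operations. The usual choice is $w=\Theta(\lg n)$, and $w=1$ gives the \emph{bit-probe model}. We allow any $w\ge 1$, any number of cells, and free preprocessing. Every operation knows its position in the sequence and may consult a common random string. On each fixed sequence, each query must be answered correctly with probability at least $2/3$.

Fix a number $U$ of updates, which the data structure may know in advance. It has \emph{amortized} update and query times $t_u,t_q\ge1$ if every sequence with $U$ updates and any number $V$ of queries costs at most $Ut_u+Vt_q$ probes in expectation.

\smallskip
\noindent {\bf Previous Work.}
The \emph{chronogram} of Fredman and Saks~\cite{FS} cuts the past into epochs of geometrically growing length, and shows that a query must visit most epochs. P\u{a}tra\c{s}cu and Demaine~\cite{PD} reached $\Omega(\lg n)$ by counting the information that passes from one time interval to the next. P\u{a}tra\c{s}cu and Tarni\c{t}\u{a}~\cite{PT} built this accounting into the chronogram. They also proved a bit-probe bound of $\Omega((\lg n/\lg\lg n)^2)$. We know of no higher bit-probe bound for an explicit problem with $O(\lg n)$-bit operations and one-bit answers.

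Larsen~\cite{LarsenRange,LarsenPoly} combined the chronogram with \emph{cell sampling}~\cite{Siegel,PTW}. For polynomial evaluation over a large field $\F$, with worst case update time, he proved
\[
t_q=\Omega\left(\frac{\lg|\F|\cdot\lg n}{\lg(wt_u)\cdot\lg(wt_u/\lg|\F|)}\right).
\]
For $w=\Theta(\lg|\F|)=\Theta(\lg n)$, this has order $(\lg n/\lg\lg n)^2$ already at $t_u=\lg n$. Clifford, Gr{\o}nlund and Larsen~\cite{CGL} treated matrix vector multiplication.

These proofs need long answers. For one-bit answers, Larsen, Weinstein and Yu~\cite{LWY} proved $\widetilde\Omega(\lg^{3/2}n)$ for range parity and for polynomial evaluation under coefficient updates. Ko~\cite{Ko1} recently reached $\Omega((\lg n/\lg(t_uw))^2)$ for the multiphase problem. His proof uses the fact that each query refers to its own long, preprocessed input.

\smallskip
\noindent {\bf Amortized lower bounds.}
Weinstein and Yu~\cite{WY} obtained an amortized bound of $\Omega((\lg n/\lg\lg n)^2)$ for weighted range counting. Bhattacharya et al.~\cite{BHN} showed that polynomial evaluation needs this much time per update or per query. They proved the same for matrix vector multiplication, with an extra factor $n$ in the query time. Ko~\cite{Ko2} extended his trade-off to amortized multiphase disjointness with small constant error.

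\smallskip
\noindent {\bf Remark.}
For $w=\Theta(\lg n)$, our query bounds exceed those of~\cite{BHN} by an unbounded factor when $t_u\le\lg^{1+o(1)}n$. For this cell size we do \emph{not} prove $\max(t_u,t_q)=\omega((\lg n/\lg\lg n)^2)$ for polynomial evaluation. Theorem~\ref{thm:tight} shows that such a bound is false at the generality of our framework. Also, our one-bit result concerns the root updates of~\cite{LarsenPoly,BHN}. It does not cover the problems of~\cite{LWY}.

\subsection{Our Results}

Time is measured in updates, and $X,Y$ denote intervals of time. The framework rests on the following property, which makes no reference to data structures.

\begin{definition}\label{def:sep}
Fix constants $\kappa\in(0,1)$ and $c_0\ge1$. Let $1/c_0\le\delta\le c_0\lg N$ and $(\lg N)/c_0\le h\le N^\kappa$. Let $\O$ consist of $U\ge2N$ independent random updates, each taking at most $2^{c_0\delta}$ values, together with a distribution on queries. We call $\O$ \emph{$(N,\delta,h)$-separating} if the following holds.
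\begin{itemize}
\item Take any time $N\le\sigma\le U$ and any interval $X\subseteq(\sigma-N,\sigma]$ with $|X|\ge N^\kappa$. Fix the updates outside $X$. Let $f(x,q)$ be the correct answer to the query $q$ at time $\sigma$ when the updates in $X$ are $x$. Then for every $x'$,
\[
\Pr_x\Big[\Pr_q[f(x,q)=f(x',q)]>2^{-h}\Big]\le2^{-\delta|X|}.
\]
\end{itemize}
\end{definition}

Informally, each update carries $\delta$ bits, and the answer to a random query is an $h$-bit fingerprint of the last $N$ updates. Our trade-off is
\[
\Phi_c(\lambda):=\frac{2^{c/\lambda}\,\lg N}{\lg(2+\lambda)}\cdot\frac{h}{\lg(\lambda+\lg h)}.
\]
Roughly, the first factor counts the epochs and the second counts the probes per epoch.

\begin{theorem}\label{thm:framework}
There are constants $c,\eps>0$, depending only on $\kappa$ and $c_0$, with the following property. Consider a data structure with amortized times $t_u,t_q$ for a problem that has an $(N,\delta,h)$-separating sequence. Put
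\[
\bw:=w+\lg\lg N\qquad\text{and}\qquad\lambda:=\frac{t_u\bw}{\delta\lg N}.
\]
If $t_uw\le N^\eps$ and $\lambda\ge1/\bw$, then $t_q=\Omega(\Phi_c(\lambda))$.
\end{theorem}

The proof is in Section~\ref{sec:framework}. It uses the accounting of~\cite{PD,PT} to increase the number of epochs. Its new ingredient is to sample \emph{blocks of time} in place of cells. A block is described by its updates and by what it reads from earlier parts of its epoch. This can be much shorter than the list of cells that it writes.

\smallskip
\noindent {\bf Our Result on Dynamic Online Matrix Vector Multiplication (OMv).}

\smallskip
\noindent The data structure maintains an $n\times n$ matrix over $\F$, initially zero.
\begin{itemize}
\item {\sc Update}$(i,j,x)$: Write $x\in\F$ into the entry $(i,j)$.
\item {\sc Query}$(v)$: Return the product of the matrix with $v\in\F^n$.
\end{itemize}

\begin{theorem}\label{thm:omv}
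Let $2\le|\F|\le n^{O(1)}$ and $U\ge n^2$. Then dynamic OMv has an $(N,\delta,h)$-separating sequence with $N=\lfloor n^2/2\rfloor$, $\delta=\frac14\lg|\F|$ and $h=\frac n8\lg|\F|$.
\end{theorem}

In the corollaries, $c$ and $\eps$ denote sufficiently small positive constants.

\begin{corollary}\label{cor:omv}
Let $|\F|=n^{\Theta(1)}$, $w=\Theta(\lg n)$ and $t_u=\lambda\lg n\le n^\eps$. Then dynamic OMv requires
\[
t_q=\Omega\left(\frac{2^{c/\lambda}\,n\lg^2n}{\lg(2+\lambda)\cdot\lg(\lambda+\lg n)}\right).
\]
\end{corollary}

\begin{proof}
Combine Theorems~\ref{thm:framework} and~\ref{thm:omv}. The two definitions of $\lambda$ differ by a constant factor. The condition $\lambda\ge1/\bw$ holds once we increase $t_u$ by a constant factor.
\end{proof}

\noindent {\bf Our Results on Dynamic Polynomial Evaluation.}

\smallskip
\noindent The data structure maintains roots $r_1,\dots,r_n\in\F$, initially zero.
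\begin{itemize}
\item {\sc Update}$(i,x)$: Replace $r_i$ by $x\in\F$.
\item {\sc Query}$(q)$: Return $\prod_i(q-r_i)$, where $q\in\F$.
\end{itemize}
We assume $|\F|=n^{\Theta(1)}$ and $U\ge n$. The field may have fewer than $n$ elements.

\begin{theorem}\label{thm:poly}
For every $N=n^{\Theta(1)}$ with $N\le\min(n/2,\sqrt{|\F|})$, dynamic polynomial evaluation has an $(N,\delta,h)$-separating sequence with $\delta=h=\frac12\lg|\F|$.
\end{theorem}

For a constant $\eta\in(0,1)$, call a predicate $\chi:\F\to\{\pm1\}$ \emph{$\eta$-unbiased} if $|\sum_{v\ne0}\chi(v)\psi(v)|\le|\F|^{1-\eta}$ for every multiplicative character $\psi$, including the trivial one. The following two predicates are $\frac13$-unbiased in large fields; see~\cite{IK} for the estimates.
\begin{itemize}
\item Any coordinate bit of $\F_{2^d}$. This is a nontrivial additive character, so the sums are Gauss sums, of modulus at most $\sqrt{|\F|}$.
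\item The least significant bit of $v\in\{0,\dots,p-1\}=\F_p$. The sum vanishes for trivial $\psi$. Otherwise it equals $2\psi(2)\sum_{0<v<p/2}\psi(v)$, which is $O(\sqrt p\lg p)$ by the P\'olya--Vinogradov inequality.
\end{itemize}

\begin{theorem}\label{thm:bit}
Let $\chi$ be $\eta$-unbiased, and suppose that a query only returns $\chi(\prod_i(q-r_i))$. Then the statement of Theorem~\ref{thm:framework} holds for this problem, with $N=\lfloor\min(n/2,|\F|^{\eta/2})\rfloor$ and $\delta=h=\frac12\lg|\F|$.
\end{theorem}

\begin{corollary}\label{cor:poly}
Consider dynamic polynomial evaluation, where a query returns either the value or an $\eta$-unbiased predicate of it.
\begin{enumerate}
\item If $w=\Theta(\lg n)$ and $t_u=\lambda\lg n\le n^\eps$, then
\[
t_q=\Omega\left(\frac{2^{c/\lambda}\,\lg^2n}{\lg(2+\lambda)\cdot\lg(\lambda+\lg\lg n)}\right).
\]
\item For every $w\ge1$, either $t_u>\lg^2n$ or $t_q=\Omega\big((\lg n/\lg(w+\lg\lg n))^2\big)$.
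\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorems~\ref{thm:framework},~\ref{thm:poly} and~\ref{thm:bit}, where $\delta$, $h$ and $\lg N$ are all $\Theta(\lg n)$. The first part follows as in Corollary~\ref{cor:omv}. For the second part we may take $t_u=\lg^2n$, which gives $\lambda=\Theta(\bw)$. If $t_uw>N^\eps$, then the claim is trivial.
\end{proof}

\noindent {\bf Our Result on the Optimality of the Framework.}

\smallskip
\noindent For $w,\delta=\Theta(\lg N)$, only the constants in Theorem~\ref{thm:framework} can be improved.

\begin{theorem}\label{thm:tight}
Let $\lg N\le h\le N^\kappa$ and $1/\lg N\le\lambda\le\sqrt N$. There is a dynamic problem, with $O(\lg N)$-bit updates and $O(h)$-bit queries and answers, that has an $(N,\Theta(\lg N),h)$-separating sequence with $U=2N$. It also has a deterministic data structure with $w=\Theta(\lg N)$, $t_u=O(\lambda\lg N)$ and $t_q=O(\Phi_2(\lambda))$.
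\end{theorem}

\section{Proof of Theorem~\ref{thm:framework}}\label{sec:framework}

We choose $\eps$ small in terms of $\kappa$, then $c$ small in terms of $\eps,\kappa,c_0$, and then let $N$ be large.

\smallskip
\noindent {\bf Steps and the test query.}
After each update of $\O$, we repeatedly toss a coin with heads probability $p=t_u/(t_u+t_q)$. Each head issues an independent random query, and we stop at the first tail. An update and the queries that follow it form a \emph{step}. A step has $t_u/t_q$ queries in expectation, so the expected total cost is at most $2Ut_u$. We add to each step one dummy read of an unused cell. The expected total is then at most $3Ut_u$.

Pick $\sigma\in(N,U]$ uniformly, so that each value has probability at most $2/U$. At the end of step $\sigma$ we run an extra random query $q$, the \emph{test query}, on a copy of the memory. Let $c_{\sigma,j}$ be the expected cost of a random query issued after exactly $j$ queries of step $\sigma$. In expectation, the real queries of this step cost $\sum_jp^{j+1}c_{\sigma,j}$. The test query costs $\sum_j(1-p)p^jc_{\sigma,j}$, which is $t_q/t_u$ times as much. Averaged over $\sigma$, its expected cost is thus at most $4t_q$.

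The \emph{background} consists of $\sigma$, the coin tosses, the real queries, and the random string of the data structure. It is independent of the updates and of $q$.

\smallskip
\noindent {\bf Parameters.}
Put $\gamma:=2^{-2c/\lambda}$ if $\lambda\le2c$, and $\gamma:=(2+\lambda)^2/c^2$ otherwise. Define
\[
\zeta:=\lceil t_uw(2+\gamma+1/\gamma)\lg N\rceil,\qquad z:=\lceil h\rceil\zeta^2,\qquad s:=(2+\lambda)\lg^3z.
\]
We have $1/\lambda\le\bw\le t_u\bw\le c_0\lambda\lg^2N$, and hence $1/\lambda\le\sqrt{c_0}\lg N$. Also $\lambda\le N^\eps$. It follows that
\begin{equation}\label{eq:zeta}
\zeta\le N^{4\eps}\qquad\text{and}\qquad\lg\zeta=O(\lg\lg N+\lg(2+\lambda)+1/\lambda).
\end{equation}
Let $g:=\lg(1+\gamma)\lg(2+1/\gamma)/\gamma$. In the two cases we have $g=O(c/\lambda)$ and $g=O(\gamma^{-3/4})$, respectively. So, with an absolute implied constant,
\begin{equation}\label{eq:g}
g\lambda\lg(2+\lambda)=O(c).
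\end{equation}

\noindent {\bf Epochs.}
Let $\ell_0:=\lceil N^{(1+\kappa)/2}\rceil$ and $\ell_i:=\lceil(1+\gamma)\ell_{i-1}\rceil$. Let $k$ be the largest index with $\ell_k\le N$. For $1\le i\le k$, the epoch $X_i$ consists of the steps in $(\sigma-\ell_i,\sigma-\ell_{i-1}]$. Its length $m_i$ lies between $\gamma\ell_{i-1}$ and $2\gamma\ell_{i-1}$. For small $\eps$ we get
\begin{equation}\label{eq:epochs}
k=\Theta\left(\frac{\lg N}{\lg(1+\gamma)}\right),\qquad m_i\ge N^\kappa\zeta^6,\qquad m_{i+j}\ge\tfrac12(1+\gamma)^jm_i.
\end{equation}
Here the implied constants depend only on $\kappa$, and $k\ge12$. We will prove
\begin{equation}\label{eq:goal}
t_q=\Omega(kh/\lg s).
\end{equation}
This implies the theorem, because $k=\Omega(2^{2c/\lambda}\lg N/\lg(2+\lambda))$, while~\eqref{eq:zeta} gives
\[
\lg s=O(\lg(\lambda+\lg h+1/\lambda))=O(2^{c/\lambda}\lg(\lambda+\lg h)).
\]
In proving~\eqref{eq:goal}, we may assume that $t_q\le kh$.

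The \emph{span} of a write is the number of probes in its step. The span of a read is the number of probes in all the steps from that of the latest write to its cell up to its own, inclusive. It is infinite if there is no such write. We use three counters.
\begin{itemize}
\item $P_i$ is the number of probes in the steps $(\sigma-\ell_i,\sigma]$.
\item $T_i$ is the number of reads in the steps $(\sigma-\ell_{i-1},\sigma]$ whose cell was, at that moment, last written in $X_i$.
\item $G_i$ is the sum of $\min(1,z\cdot\spn/m_i)$ over the probes in $X_i$ of span at most $zm_i$.
\end{itemize}

\begin{lemma}\label{lem:good}
There is a constant $A$, depending only on $\kappa$, such that for uniform $i\in\{1,\dots,k\}$ all of the following hold with probability at least $199/200$. In this case we call $X_i$ \emph{good}.
\begin{enumerate}
\item $P_i\le A\zeta m_i/\lg N$.
\item $T_i\le Agt_um_i/\lg N$.
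\item $G_i\le At_um_i\lg z/\lg N$.
\item The test query makes at most $t:=At_q$ probes, and at most $\tau:=At_q/k$ of the cells that it probes were last written in $X_i$.
\end{enumerate}
\end{lemma}

The next lemma compresses an epoch. Fix the background and an epoch $X$ of length $m$. Let $J\supseteq X$ be an interval that starts with $X$ and ends by time $\sigma$, and fix the updates in $J\setminus X$. Let $W$ be the partial map that sends each cell written in $J$ to its content at the end of $J$.

The \emph{record} $Z$ of $J$ consists of the updates in $X$ and, if $J$ has at most $\zeta m$ probes, the sequence of contents read in $J$. In the latter case the record is \emph{complete}, and it determines all probes of $J$. Two partial maps \emph{agree on} a set $S$ if their restrictions to $S$ have the same domain and the same values.

\begin{lemma}\label{lem:sketch}
There are a public random string $\xi$, a message $M=M(Z,\xi)$ taking at most $2^{\delta m/4}$ values, and a partial map $\tW$ with the following properties.
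\begin{enumerate}
\item The map $\tW$ is determined by $(Z,\xi)$. It is also determined by $M$, $\xi$ and the memory before $X$.
\item Fix an execution in which $X$ is good. Then $Z$ is complete. Let $S$ be any set of at most $t$ cells, at most $\tau$ of which have their last write of $J$ inside $X$. Then $\tW$ agrees with $W$ on $S$ with probability at least $\rho:=s^{-\tau}/2$ over $\xi$.
\end{enumerate}
\end{lemma}

We prove these lemmas in Sections~\ref{sec:good} and~\ref{sec:sketch}. We also need a simple observation.

\begin{lemma}\label{lem:collision}
Let $\sim$ be a relation with $\Pr_x[x\sim x']\le\nu$ for every $x'$. Let $M$ be a random variable taking at most $K$ values. If $x,x'$ are drawn independently from the law of $x$ given $M$, then $\Pr[x\sim x']\le K\nu$.
\end{lemma}

\begin{proof}
For every value $\mu$ of $M$ and every $x'$, we have $\Pr[M=\mu]\cdot\Pr[x\sim x'\mid M=\mu]\le\nu$. Average over $x'$ given $\mu$, and sum over $\mu$.
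\end{proof}

\noindent {\bf Proof of~\eqref{eq:goal}.}
Pick a uniform epoch $X$, with updates $x$, and let $J$ end at $\sigma$. The decoder knows the background, the interval $X$, all other updates, $\xi$ and $M$. She overwrites the memory before $X$ with $\tW$ and runs the test query for at most $t$ probes.

With probability at least $1/2$, the epoch is good and the data structure answers correctly. Apply Lemma~\ref{lem:sketch} to the cells probed by the test query. It shows that the decoder is correct with probability at least $\rho/2$.

Now resample $x'$ conditioned on the decoder's knowledge. By Jensen's inequality, her output is correct for both $x$ and $x'$ with probability at least $\rho^2/4$. The query $q$ is independent of $(x,x')$. So Definition~\ref{def:sep}, Lemma~\ref{lem:collision} and~\eqref{eq:epochs} give
\[
\rho^2/4\le\Pr[f(x,q)=f(x',q)]\le2^{-h}+\E\big[2^{-3\delta|X|/4}\big]\le2^{1-h}.
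\]
Hence $\tau\lg s\ge(h-5)/2$, which is~\eqref{eq:goal}.

\subsection{Proof of Lemma~\ref{lem:good}}\label{sec:good}

We bound five expectations and then apply Markov's inequality to each, with a factor of $1000$. For $D\ge1$ we use
\begin{equation}\label{eq:geom}
\sum_{j\ge0}\min\big(1,D(1+\gamma)^{-j}\big)\le\frac{\lg D}{\lg(1+\gamma)}+2+\frac1\gamma.
\end{equation}

A probe is counted in $P_i$ for at most $\ell_i\le(1+1/\gamma)m_i$ values of $\sigma$. So $\E[P_i/m_i]\le6t_u(1+1/\gamma)\le6\zeta/\lg N$.

Next, consider a read that occurs $a$ steps after the latest write to its cell. It can be counted in $T_i$ only if $a<\ell_i$, and then for at most $\min(a,m_i,\ell_{i-1})$ values of $\sigma$. Divide this number by $m_i$ and sum over $i$. The first epoch with $\ell_i>a$ contributes at most $\min(1,1/\gamma)$. The $j$th epoch after it has length at least $\gamma a(1+\gamma)^{j-1}$. So the sum is at most
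\[
\min(1,1/\gamma)+\sum_{j\ge0}\min\big(1,\gamma^{-1}(1+\gamma)^{-j}\big)=O\left(\frac{\lg(2+1/\gamma)}{\gamma}\right).
\]
We multiply by $3Ut_u\cdot2/U$ and divide by $k$. This gives $\E[T_i/m_i]=O(gt_u/\lg N)$.

A probe lies in $X_i$ for at most $m_i$ values of $\sigma$. By~\eqref{eq:epochs} and~\eqref{eq:geom}, a probe of span $b$ satisfies
\[
\sum_{i:\,m_i\ge b/z}\min(1,zb/m_i)\le\sum_{j\ge0}\min\big(1,2z^2(1+\gamma)^{-j}\big)=O\left(\frac{\lg z}{\lg(1+\gamma)}\right),
\]
since $z\ge1+\gamma$. In the same way as before, $\E[G_i/m_i]=O(t_u\lg z/\lg N)$.

Finally, the test query makes at most $4t_q$ probes in expectation. Every cell was last written in at most one epoch, so a uniform epoch accounts for at most $4t_q/k$ of the probed cells. \qed

\subsection{Proof of Lemma~\ref{lem:sketch}}\label{sec:sketch}

\noindent {\bf Preliminaries.}
A sorted list of $r\le N^{O(1)}$ integers from $[0,P]$ has a \emph{gap code} with modulus $B$. We write $r$, and then for each gap its quotient by $B$ in unary and its remainder in binary. This takes at most $r(\lg B+2)+P/B+O(\lg N)$ bits.

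Number the probes of $X$ in order, and let $\theta:=\lfloor m/z\rfloor$. Given a residue modulo $\theta$, mark the probes whose number has this residue. A step is \emph{cut} if it contains a marked probe. We define two kinds of \emph{items}.
\begin{itemize}
\item A \emph{block} is a maximal run of steps of $X$ that are not cut. It has fewer than $\theta$ probes, and so fewer than $\theta$ steps. A read in a block is \emph{foreign} if its cell was last written in $X$, but before the block.
\item A \emph{single} is a cell whose last write in $X$ lies in a cut step.
\end{itemize}
Every cell written in $X$ has an \emph{owner}: the block that contains its last write in $X$, or the cell itself if it is a single. The encoder picks the first residue that minimizes the total number $G$ of foreign reads and singles. A complete record determines all of this.

The string $\xi$ selects each item independently with probability $1/s$, using one coin per probe number. It also contains an independent, fully random hash function from cells to $\{1,\dots,mz\zeta^2\}$.

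\smallskip
\noindent {\bf Encoding.}

\noindent {\bf Step 1.} List the reads in $J\setminus X$ whose cell was last written in $X$. Send their contents, and their positions in the gap code with modulus $\zeta$.

\noindent {\bf Step 2.} For every selected block, send its endpoints within $X$ and its updates. Send its foreign reads in the format of Step~1.

\noindent {\bf Step 3.} Sort the selected singles by hash value. Send their contents, and their hash values in the gap code with modulus $z\zeta^3$.

If the record is incomplete, or if the string is longer than $\delta m/5$, send a failure symbol instead. So there are at most $2^{\delta m/4}$ messages.

\smallskip
\noindent {\bf Decoding.}
On the failure symbol, $\tW$ is empty. Otherwise the decoder simulates every selected block separately, and also the interval $J\setminus X$. A listed read takes its content from the message. Any other read returns the latest write of the current simulation or, if there is none, the content before $X$. By the choice of the listed reads, all these simulations are exact.

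She defines $\tW$ at a cell by the first of the following rules that applies, and leaves it undefined if none does.
\begin{itemize}
\item[(a)] If the cell is written in $J\setminus X$, use its last content there.
\item[(b)] If its hash value was sent in Step~3, use the first content sent with it.
\item[(c)] If a selected block writes it, use the last such write.
\end{itemize}
Since the simulations are exact, $\tW$ is also determined by $(Z,\xi)$. This proves the first part of the lemma.

\smallskip
\noindent {\bf Length of the encoding.}
Let $X=X_i$ be good. Then $P_i/\zeta=o(m)$, so the record is complete. By~\eqref{eq:zeta} and $1/\lambda\le\bw$, we have $w+\lg\zeta+2=O(\bw\lg(2+\lambda))$. Hence Step~1 uses
\[
O\big(T_i\bw\lg(2+\lambda)\big)+o(m)=O\big(g\lambda\lg(2+\lambda)\big)\cdot\delta m+o(m)
\]
bits. For large $N$ the implied constant does not depend on $c$. By~\eqref{eq:g}, this is at most $\delta m/20$ when $c$ is small.

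A read can be foreign, and a write can produce a single, only if the steps that define its span lie in $X$ and contain a marked probe. Such a span is at most $P_i\le zm$. For a uniform residue, these steps contain a marked probe with probability at most $\min(1,\spn/\theta)$. So $G\le2G_i$.

The \emph{cost} of an item is the number of bits it adds to the above bounds on the code length. A single costs $w+O(\lg z)$, and Step~3 has a fixed overhead of $o(m)$ bits. There are $O(\zeta z)$ blocks, so their $O(\lg N)$-bit headers sum to $o(m)$ by~\eqref{eq:epochs}. The total cost of \emph{all} items is therefore
\[
O(\delta m)+G\cdot(w+O(\lg z))=O\big((1+\lambda\lg^2z)\,\delta m\big)=o(s\delta m).
\]
Also, each item costs $O(\theta\zeta)$. Since $\tau\le Ah$, any $\tau$ items cost $O(m/\zeta)=o(\delta m)$ together.

\smallskip
\noindent {\bf Success probability.}
At most $\tau$ cells of $S$ have their last write of $J$ in $X$. Their owners are all selected with probability at least $s^{-\tau}$. Condition on this event. The selected items then have expected cost $o(\delta m)$. So with probability $1-o(1)$ they cost at most $\delta m/10$, and the encoder does not fail.

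In that case at most $\delta m$ singles are selected. Note that $t\le Akh\le z$, since $k=O(\zeta)$. So the probability that some cell of $S$ shares its hash value with a different selected single is at most $t\delta m/(mz\zeta^2)=o(1)$.

Suppose that there is no such collision, and take a cell of $S$. If it is written in $J\setminus X$, then rule~(a) gives its correct content. If it is written only in $X$, then its owner is selected, and rule~(b) or~(c) gives its correct content. If it is not written in $J$, then no rule applies. Thus $\tW$ agrees with $W$ on $S$ with probability at least $(1-o(1))s^{-\tau}\ge\rho$. \qed

\section{Proof of Theorem~\ref{thm:omv}}

\subsection{Defining the random input sequence \texorpdfstring{$\O$}{O}}

Let $\kappa:=2/3$, and index rows and columns modulo $n$. The $j$th update writes a uniform element of $\F$ into row $j$ and column $j+\lfloor j/n\rfloor$. A query is a uniform vector of $\F^n$. The updates sweep the cyclic diagonals one after another, so any $n^2$ consecutive updates touch distinct entries.

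\subsection{Proving that \texorpdfstring{$\O$}{O} is separating}

Take $X$ as in Definition~\ref{def:sep}, and let $m:=|X|\ge4n$. Its entries meet every row and every column at most $d:=2m/n$ times. Fix $x'$. The difference $D$ of the matrices defined by $x$ and $x'$ is uniform among the matrices supported on these $m$ entries. The two answers coincide with probability $|\F|^{-\operatorname{rank}D}$, which exceeds $2^{-h}$ only if $\operatorname{rank}D<n/8$.

We can describe a matrix $D$ of rank $r<n/8$ as follows. First give a set of $r$ rows that form a basis of the row space, together with their entries. The row space determines $r$ pivot columns, and each row is determined by its entries in these columns. Then give the entries of these columns. So there are at most $2^n|\F|^{2dn/8}=2^n|\F|^{m/2}$ such matrices. Their total probability is at most $2^n|\F|^{-m/2}\le|\F|^{-m/4}=2^{-\delta m}$. \qed

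\section{Proof of Theorem~\ref{thm:poly}}\label{sec:poly}

\subsection{Defining the random input sequence \texorpdfstring{$\O$}{O}}

Let $\kappa:=1/2$. The $j$th update sets the root with index $1+(j\bmod N)$ to a uniform element $u_j\in\F$. A query is a uniform $q\in\F$. At time $\sigma\ge N$, its answer is
\begin{equation}\label{eq:value}
q^{n-N}\prod_{\sigma-N<j\le\sigma}(q-u_j).
\end{equation}

\subsection{Proving that \texorpdfstring{$\O$}{O} is separating}

Let $m:=|X|$. Write $x\sim x'$ if $x$ and $x'$ are equal as multisets. For every $x'$,
\begin{equation}\label{eq:multiset}
\Pr_x[x\sim x']\le m!/|\F|^m\le|\F|^{-m/2}=2^{-\delta m}.
\end{equation}
If $x\not\sim x'$, then their factors in~\eqref{eq:value} form distinct monic polynomials of degree $m$. These agree in at most $m-1$ points. The remaining factors vanish in at most $N-m+1$ points. So the two answers coincide with probability at most $N/|\F|\le2^{-h}$. \qed

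\section{Proof of Theorem~\ref{thm:bit}}

We keep the sequence of Section~\ref{sec:poly} and the notation of Section~\ref{sec:framework}. Lemmas~\ref{lem:good} and~\ref{lem:sketch} do not depend on what a query returns. So~\eqref{eq:goal} follows if we show that $\rho\le N^{-\Omega(1)}$.

Guessing one bit with probability $\rho$ is no contradiction. We therefore compress two distant epochs at once, and let each of them check the simulated query. We take two ideas from Ko: checking a simulation against the true memory~\cite{Ko1}, and equalizing the acceptance probabilities to handle errors~\cite{Ko2}. To decorrelate the two epochs, we condition on independent reruns of the newer one. This is a standard use of the chain rule; compare~\cite{RT,KW}.

\subsection{Defining the experiment}

Let $Y$ be uniform among the $\lfloor k/3\rfloor$ newest epochs, and $X$ among the $\lfloor k/3\rfloor$ oldest. Denote their updates by $y$ and $x$. By Lemma~\ref{lem:good}, both are good with probability at least $24/25$. By~\eqref{eq:epochs}, we have $|X|\ge N^{3\mu}|Y|$ for an absolute constant $\mu>0$. We take $\eps\le\mu/5$ and $R:=\lceil N^\mu\rceil$.

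Apply Lemma~\ref{lem:sketch} to $Y$, with the interval ending at $\sigma$. Apply it also to $X$, with the interval ending just before $Y$. Subscripts distinguish the two applications, and the strings $\xi_X,\xi_Y$ are independent.

For a complete record $Z$ and a set $S$ of cells, let $\pi(Z,S)$ be the probability over $\xi$ that $\tW$ agrees with $W$ on $S$. Put $\pi:=0$ for incomplete records. Each application gets a further independent uniform variable $v\in[0,1]$. We say that $Z$ \emph{accepts} $S$ if
\[
\pi(Z,S)\ge\rho,\qquad\tW\text{ agrees with }W\text{ on }S,\qquad\text{and}\qquad v\le\rho/\pi(Z,S).
\]
For fixed $Z$ and $S$ with $\pi(Z,S)\ge\rho$, this has probability exactly $\rho$.

Let $\B$ consist of the background, the intervals $X$ and $Y$, all other updates, and $\xi_X,\xi_Y,v_X,v_Y$. Given $\B$, draw $x$ and $y_1$ uniformly, and compute $M_Y$ from this execution. Then draw $y_2,\dots,y_{R+1}$ independently from the law of $y_1$ given $(x,M_Y)$. Let $Z_l$ be the record for $Y$ in the execution with updates $(x,y_l)$.

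Pick $r\in\{1,\dots,R\}$ uniformly. The \emph{true} execution is the one with $y:=y_{r+1}$. For every $\B$, the pair $(x,y)$ is uniform. So the true execution has the original distribution, and it is independent of $\xi_X,\xi_Y,v_X,v_Y$.

The decoder receives $\B$, $r$ and $\M:=(M_X,Z_1,\dots,Z_r)$. She obtains $\tW_X$ from $M_X$, and $\tW_Y$ from $Z_1$. All the executions have the same $\tW_Y$, because they share $M_Y$ and the memory before $Y$. She overwrites the memory before $X$ with $\tW_X$ and then with $\tW_Y$, and runs the test query for at most $t$ probes.

Let $S$ be the set of cells that she probes. Let $o\in\{\pm1\}$ be her output, with $o:=0$ if the query does not finish. Define the indicators
\[
a:=[\,Z_X\text{ accepts }S\setminus\dom\tW_Y\,]\qquad\text{and}\qquad b:=[\,Z_{r+1}\text{ accepts }S\,].
\]
Write the true value~\eqref{eq:value} as $\alpha\beta$, where $\beta$ is the product of the factors from $Y$ and $\alpha$ is the product of all other factors. We bound $\Gamma:=\E[a\,b\,o\,\chi(\alpha\beta)]$ from both sides.

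\subsection{Bounding the correlation}

\begin{lemma}\label{lem:low}
We have $\Gamma\ge\rho^2/4$.
\end{lemma}

\begin{proof}
Define $S^*$ and $o^*$ like $S$ and $o$, but using the true memory. Let $a^*$ indicate that $Z_X$ accepts $S^*\setminus\dom W_Y$. Let $b^*$ indicate that $Z_{r+1}$ accepts $S^*$.

If $ab=1$, then the simulated and the true memory agree on $S$. So the two runs coincide, $S\setminus\dom\tW_Y=S^*\setminus\dom W_Y$, and $a^*b^*=1$. In the same way, $a^*b^*=1$ implies that the runs coincide and $ab=1$. Hence $abo=a^*b^*o^*$.

Fix the true execution and $q$. Then $\E[a^*b^*]$ is either $0$ or $\rho^2$. If both epochs are good, then it is $\rho^2$ by Lemma~\ref{lem:sketch}, and $o^*$ is the answer of the data structure. That answer has correlation at least $1/3$ with $\chi(\alpha\beta)$. Thus $\Gamma\ge\rho^2(1/3-1/25)$.
\end{proof}

\begin{lemma}\label{lem:up}
We have $\Gamma\le N^{-\Omega(1)}$.
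\end{lemma}

\begin{proof}
Fix $\B$ and $q$. The pair $(\alpha,a)$ is a function of $(x,Z_1)$, and it does not depend on $r$. By the chain rule,
\[
\sum_{r=1}^RI\big(\alpha,a\,;\,Z_{r+1}\mid M_X,Z_1,\dots,Z_r\big)\le\lg(2|\F|).
\]
Now condition on $(\B,q,r,\M)$. Then $o$ is fixed, and $(\beta,b)$ is a function of $Z_{r+1}$. Replace the conditional law of $(\alpha,a)$ and $(\beta,b)$ by the product of its two marginals. By Pinsker's inequality, this changes $\Gamma$ by at most $2\sqrt{\lg(2|\F|)/R}$.

The singular values of the matrix $(\chi(\alpha\beta))_{\alpha,\beta\ne0}$ are the moduli of the character sums of $\chi$. So its spectral norm is at most $|\F|^{1-\eta}$. Let $\cp$ denote collision probability under the conditioning. Under the product law,
\[
\big|\E[ab\,\chi(\alpha\beta)]\big|\le\Pr[\alpha=0]+\Pr[\beta=0]+|\F|^{1-\eta}\sqrt{\cp(\alpha)\cp(\beta)}.
\]
On average, the first two terms sum to at most $(N+1)/|\F|$.

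Each $Z_l$ has $O(\zeta w|Y|)=O(N^\mu|Y|)$ bits. So $Z_1,\dots,Z_r$ have $o(|X|)$ bits, and $\M$ takes at most $2^{\delta|X|/2}$ values. Draw $x,x'$ independently given $(\B,r,\M)$. By~\eqref{eq:multiset} and Lemma~\ref{lem:collision}, we have $x\sim x'$ with probability at most $2^{-\delta|X|/2}$. Otherwise the two values of $\alpha$ coincide for at most $N$ queries, as in Section~\ref{sec:poly}. Since $q$ is independent of everything else, $\E[\cp(\alpha)]\le2N/|\F|$.

By convexity, conditioning also on $x$ can only increase $\E[\cp(\beta)]$. Under this conditioning, $y$ has the law of $y_1$ given $(x,M_Y)$. The message $M_Y$ takes at most $2^{\delta|Y|/4}$ values, so the same argument gives $\E[\cp(\beta)]\le2N/|\F|$. By the Cauchy--Schwarz inequality,
\[
\Gamma\le2\sqrt{\lg(2|\F|)/R}+(N+1)/|\F|+2N|\F|^{-\eta}.
\]
This is $N^{-\Omega(1)}$, because $|\F|^\eta\ge N^2$.
\end{proof}

Lemmas~\ref{lem:low} and~\ref{lem:up} give $\tau\lg s=\Omega(\lg N)=\Omega(h)$. This proves~\eqref{eq:goal}, and with it Theorem~\ref{thm:bit}.

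\section{Proof of Theorem~\ref{thm:tight}}

We start from the logarithmic method~\cite{BS}, and let a query probe redundant tables, as in Siegel's hashing~\cite{Siegel}. To gain the factor $\lg\lg h$, several levels share the same tables. For this we release each codeword gradually, as in the tree codes of Evans, Klugerman and Schulman~\cite{Schulman}. The construction is probabilistic, and the problem is defined by the outputs of the data structure.

\subsection{Defining the problem and the data structure}

Let $\K$ be a field with $N^3\le|\K|\le2N^3$. The $j$th update appends an element $u_j\in\K$, which is uniform in the sequence $\O$. Put $u_j:=0$ for $j\le0$.

If $\lambda\ge1$, let $a:=1+\lceil\sqrt\lambda\rceil$ and $b:=1$. Otherwise let $a:=1$ and $b:=\lceil2^{1/\lambda}\rceil$. Put $B:=ab$. The \emph{levels} are the powers $m=1,B,B^2,\dots$ up to $N$, and there are $L=O(\log_BN)$ of them. We split them into \emph{groups} of $d:=1+\lfloor\log_B\sqrt h\rfloor\le L$ consecutive levels; the last group may be smaller. Let $s:=2ad$ and $\tau:=\lceil8h/\lg s\rceil$.

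\smallskip
\noindent {\bf Updates.}
Consider a level $m$ in a group whose smallest level is $e$. Its \emph{periods} are the intervals $(p,p+m]$, where $p\ge0$ is a multiple of $m$. At time $p$, we encode the last $2am$ updates by a Reed--Solomon code of length $4am$. We cut the codeword into $m/e$ equal \emph{chunks}, and assign them to the times $p+e,p+2e,\dots,p+m$.

At each positive multiple of $e$, the group has one chunk from each of its levels. We apply a linear map to their concatenation and obtain a \emph{digest} in $\K^{32ae}$. There is one map for each group and time, and we choose these maps below. We store the Reed--Solomon encoding of the digest at rate $1/s$, and call it a \emph{table}.

Per update, the amortized cost is $O(a)$ for each level and $O(as)$ for each of the at most $2L/d$ groups. So $t_u=O(a^2L)=O(\lambda\lg N)$.

\smallskip
\noindent {\bf Queries.}
We first describe a randomized query. It reads the latest update. Then it visits the last $2b$ completed periods of every level $m$. In each of the $m/e$ tables that the group of $m$ wrote during such a period, it reads $\lceil\tau e/m\rceil$ independent uniform positions. It returns a fully random $\lceil2h\rceil$-bit hash of everything it has read.

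If $d=1$, then $m/e=1$. Otherwise $s\le h$, and $m/e\le\sqrt h\le\tau$. So each period costs at most $2\tau$ probes, and $t_q=O(bLh/\lg s)$. For $\lambda\ge1$ we have $s\ge\max(\sqrt\lambda,\lg h)$. For $\lambda<1$ we have $s\ge\max(2,\lg h/\lg B)$, and so $B\lg s\ge\lg\lg h$. In both cases $t_q=O(\Phi_2(\lambda))$.

\subsection{Proving that \texorpdfstring{$\O$}{O} is separating}

Consider two histories of length $\sigma$ whose first difference is at a time $j>\sigma-N$. If $j=\sigma$, then the query reads this difference. Otherwise take the level $m$ with $2m\le\sigma-j+1<2Bm$. The query visits a period $(p,p+m]$ with $p-2am<j\le p$. Indeed, if $a=1$, we take the least multiple $p\ge j$ of $m$. If $b=1$, we take the last completed period.

The differences of the digests in this period are linear in the difference of the two histories on $(p-2am,p+m]$. The latter has at most $|\K|^{3am}$ possible values. For each of them, more than half of the $m/e$ chunks of level $m$ differ.

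Choose the linear maps independently and uniformly. Each map sends a given nonzero vector to zero with probability $|\K|^{-32ae}$. So fewer than $m/(4e)$ digests differ with probability at most $2^{m/e}|\K|^{-8am}$. A union bound over the differences gives at most $|\K|^{-4}$, and there are $O(N)$ periods in total. Hence we can fix the maps so that at least $m/(4e)$ digests differ in every case.

The tables of distinct digests agree in at most a $1/s$ fraction of their positions. So the randomized query returns the same answer on the two histories with probability at most $s^{-\tau/4}+2^{-2h}\le2^{1-2h}$.

Finally, draw $N^22^{\lceil h\rceil}$ independent seeds for the randomized query, each specifying its choices for all $\sigma$. By the Chernoff bound, a given pair of histories collides on $N^2$ or more seeds with probability at most $2^{-N^2}$. There are only $2^{O(N\lg N)}$ pairs, so we can fix seeds for which this never happens.

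The queries of our problem are these seeds, with the uniform distribution. Each has an index of $O(h)$ bits. In Definition~\ref{def:sep}, the agreement probability now exceeds $2^{-h}$ only if $x=x'$. Thus $\O$ is separating with $\delta=\lg|\K|$. \qed

\end{document}
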